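\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The critical point of site and bond percolation on regular graphs:\\ the order of the second term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the correction $\Omega p_c-1$ to the mean-field critical point of site and bond percolation on a graph of degree $\Omega$. On every regular graph we bound it from above by an explicit function of the return probabilities of simple random walk. On transitive graphs we prove a lower bound. The two agree up to constants when the correction is small and the return probabilities decay as in a dimension greater than two. The proof uses neither the lace expansion nor a block construction.
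\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite connected simple graph in which every vertex has degree $\Omega$. In \emph{site} percolation the vertices, and in \emph{bond} percolation the edges, are open independently with probability $p$. The \emph{critical point} $p_c$ is the infimum of those $p$ for which an infinite open cluster exists. Counting paths gives $p_c\ge 1/(\Omega-1)$. On $\Z^d$, where $\Omega=2d$, much more is known. As $d\to\infty$,
\begin{equation}\label{eq:known}
\Omega p_c^{\rm site}=1+\tfrac52\Omega^{-1}+\tfrac{31}4\Omega^{-2}+O(\Omega^{-3}),\qquad
\Omega p_c^{\rm bond}=1+\Omega^{-1}+\tfrac72\Omega^{-2}+O(\Omega^{-3}).
\end{equation}
The first expansion is due to Heydenreich and Matzke \cite{HM22}, the second to Hara and Slade \cite{HS95}; see also \cite{HofSla06}. Both come from the lace expansion, which needs high dimension and symmetry. We ask how large the second term is on a general graph.

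Let $D$ be the transition matrix of simple random walk and $q_t=\sup_xD^t(x,x)$. The two models differ only through the parameters
\[
\kappa=1\ \text{(site)},\qquad \kappa=0\ \text{(bond)},\qquad N=\Omega^\kappa .
\]
For an integer $T\ge1$, define
\[
B_-(T)=\frac1\Omega+N\sum_{t=3}^Tt\,q_t,\qquad
B_+(T)=\frac1\Omega+N\sum_{t\ge3}\min(t,T)\,q_t .
\]
Let $T_\pm$ be the largest $T$ with $TB_\pm(T)\le1$, with $T_+=0$ if there is none. Heuristically, $TB_-(T)$ is the expected number of loops along an open path of length $T$. So $T_-$ is the length at which a cluster stops resembling a branching process, and the Ginzburg criterion of physics predicts a correction of order $1/T_-$. The extra terms in $B_+$ detect bottlenecks on larger scales.

\begin{theorem}[Upper bound on regular graphs]\label{thm:upper}
There is an absolute constant $C$ such that, for site and for bond percolation on every infinite connected regular graph with $T_+\ge C$,
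\[
\Omega p_c\le 1+C/T_+ .
\]
\end{theorem}

\begin{theorem}[Lower bound on transitive graphs]\label{thm:lower}
There is an absolute constant $c>0$ such that, for site and for bond percolation on every infinite connected vertex-transitive graph,
\[
\Omega p_c\ge 1+c/T_- .
\]
\end{theorem}

\begin{corollary}[Order of the second term]\label{cor}
Let $G$ be vertex-transitive, and suppose that for some $K,\delta>0$,
\begin{equation}\label{eq:decay}
q_{2t}\le K(s/t)^{1+\delta}q_{2s}\qquad\text{for all }t\ge s\ge2 .
\end{equation}
There is $C'=C'(K,\delta)$ such that $c/T_-\le\Omega p_c-1\le C'/T_-$ whenever $T_-\ge C'$.
\end{corollary}

Theorem~\ref{thm:upper} assumes no symmetry. Put $\rho=N\sum_{t\ge3}q_t$. Since $B_+(T)\le\Omega^{-1}+T\rho$, the theorem gives
\[
\Omega p_c\le1+C\big(\Omega^{-1}+\sqrt\rho\big)
\]
as soon as the bracket is below an absolute constant. In particular, $p_c^{\rm bond}\sim1/\Omega$ along any sequence of regular graphs for which $\sum_{t\ge1}q_t\to0$.

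\paragraph{Examples.} Table~\ref{tab} lists some consequences.

\begin{table}[h]\centering\small
\begin{tabular}{l|l|l}
graph & model & order of $\Omega p_c-1$\\ \hline
$\Z^d$, $d\to\infty$ & site, bond & $\Omega^{-1}$\\
range $L\to\infty$, growth degree $d\ge5$ & bond & $\Omega^{-1}$\\
range $L\to\infty$, growth degree $d=4$ & bond & $\Omega^{-1}\log\Omega$\\
range $L\to\infty$, growth degree $d=3$ & bond & $\Omega^{-2/3}$\\
$X_{n,k}\times\Z^3$, $k\to\infty$, $n/k\to\infty$ & site & $k^{-1}+(k/n)^{2/3}$
\end{tabular}
\caption{The second term, up to constant factors.}\label{tab}
\end{table}

The first row follows from the random-walk estimate $\sum_{t\ge3}tq_t=O(d^{-2})$; see \cite[Proposition 2.1]{HM20}.

In the next three rows we fix a Cayley graph of polynomial growth of degree $d$ and join all vertices within distance $L$. Here $q_{2t}\asymp\Omega^{-1}t^{-d/2}$. This follows from the usual Nash inequality and test function arguments (see \cite{HSC93}), which are uniform in $L$ because $D^2\ge c/\Omega$ within distance $L$.

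For the last row, let $X$ be any transitive graph and take a component of the tensor product $X\times\Z^3$. Return probabilities multiply, so \eqref{eq:decay} holds with absolute constants whatever $X$ is. If $X=X_{n,k}$ is a transitive non-bipartite Ramanujan graph with $n$ vertices and degree $k$, then $1/n\le q_{2t}(X)\le1/n+(4/k)^t$, which gives the stated order.

\paragraph{Comparison with earlier work.} The first term was identified by Kesten \cite{Kes90} for $\Z^d$ and by Penrose \cite{Pen93} for spread-out bond percolation. Spanos and Tointon \cite{ST24} extended Penrose's theorem to transitive graphs of superlinear polynomial growth.

The second term has been studied lattice by lattice. Besides \eqref{eq:known}, van der Hofstad and Sakai \cite{HofSak05} found it for spread-out percolation on $\Z^d$ with $d>6$. For $d=2,3$, Frei and Perkins \cite{FP16} proved a lower bound and Hong \cite{Hong1} an upper bound of the same order. Hong \cite{Hong2} also proved lower bounds for $d=4,5,6$. A random-walk condition similar to ours appears in the work of Nachmias \cite{Nac09} on finite graphs.

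On general graphs, percolation has been derived from isoperimetry or transience by Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}, by Easo, Severo and Tassion \cite{EST}, and, for weighted graphs, by Hartarsky, Severo and Teixeira \cite{HST}. To our knowledge, these criteria do not reach the scale of the second term.

\paragraph{What is not proved.} We obtain the order of the second term and not its constant, so we do not recover the coefficient $5/2$ in \eqref{eq:known}. Theorem~\ref{thm:upper} says nothing about recurrent graphs. Without an assumption such as \eqref{eq:decay}, the two bounds need not match. Indeed, $T_-\ge c\,\Omega^{1/3}$ always holds for bond percolation, whereas Easo and Hutchcroft \cite{EH} give transitive graphs with $\Omega\to\infty$ and $\Omega p_c^{\rm bond}>3$.

\subsection{Strategy of proof, outline of the paper}

The classical second moment method counts long open paths \cite{CD83,BPP98}. It requires two random paths to meet rarely, and in low dimensions two long random walks do not. We apply it only to paths of length about $T_+$, and we choose these paths adaptively.

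Suppose that the cluster of a given open path is finite. We keep a finite set of marked vertices, each labelled by whether it belongs to the cluster, and use the marks to guess the labels of all other vertices. An open path has a single label, so an open path through both guessed classes exposes a mistake, which we correct by adding marks.

After $j$ corrections, the guess is poor enough that a further open path of this kind is missing only with probability $e^{-2j}$. All possible histories of length $j$ together have weight at most $4^j$. Hence, with positive probability, the procedure never stops and the cluster is infinite.

The guess is a perceptron, and its analysis follows Novikoff's mistake bound \cite{Nov62}. Perceptrons with a Green's function kernel were used for learning on graphs by Herbster and Pontil \cite{HP07}. The summation over histories is in the spirit of Kleitman and Winston \cite{KW82}, and the probability estimate is Janson's \cite{Jan90}.

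Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:upper} deduces Theorem~\ref{thm:upper} from Lemma~\ref{lem:key}. That lemma is proved in Section~\ref{sec:witness}, after preparations in Section~\ref{sec:paths}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and Corollary~\ref{cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

A \emph{walk} $\pi=(x_0,\dots,x_n)$ is a sequence of consecutively adjacent vertices, and $|\pi|=n$ is its length. A \emph{path} is a self-avoiding walk. The set $[\pi]$ of \emph{elements} of $\pi$ consists of its vertices in the site model and of its edges in the bond model. We call $\pi$ \emph{open} if all its elements are open. We write $\one_\pi$ for the indicator of its vertex set.

Inner products and norms are those of $\ell^2(V)$, on which $D$ is a symmetric contraction. Inequalities between matrices are entrywise. The letters $c,C$ denote positive absolute constants. Let $\bar q_t=\sup_{x,y}D^t(x,y)$.

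\begin{observation}[Return probabilities]\label{obs}
The sequence $\bar q_t$ is nonincreasing. Moreover, $\bar q_1=\bar q_2=1/\Omega$, $\bar q_{2t}=q_{2t}$ and $\bar q_3\le(q_2q_4)^{1/2}$. For integers $T\ge4$ and $K\ge1$,
\begin{equation}\label{eq:doubling}
N\bar q_T\le CB_-(T)/T^2,\qquad B_-(KT)\le CK^2B_-(T).
\end{equation}
\end{observation}

\begin{proof}
The number $D^{t+1}(x,y)$ is an average of values of $D^t(\cdot,y)$, and $D^{s+t}(x,y)\le(q_{2s}q_{2t})^{1/2}$ by Cauchy--Schwarz. This gives the first claims. For \eqref{eq:doubling}, use $q_t\ge\bar q_T$ for even $t\le T$, and $q_t\le\bar q_T$ for $t>T$.
\end{proof}

\subsection{Parameters and kernels}

In Sections~\ref{sec:upper}--\ref{sec:witness} we fix $\ell\ge2$, a small $\eta>0$ and a multiple $T$ of $100$ such that
\begin{equation}\label{eq:standing}
T\ge\max(\ell,1/\eta),\qquad TB_+(T)\le\eta,\qquad \lambda:=\Omega p=1+\ell/T .
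\end{equation}
Constants never depend on $\ell$ or $\eta$. We always take $\eta$ small enough in terms of $\ell$, and we choose $\ell$ at the end of Section~\ref{sec:upper}. By Observation~\ref{obs},
\begin{equation}\label{eq:small}
\frac T\Omega\le\eta,\qquad TNq_3\le\eta,\qquad N\bar q_3\le\eta^{1/2},\qquad T\sum_{t\ge4}\min(t,T)N\bar q_t\le3\eta .
\end{equation}
Also $N\bar q_t\le1$ for all $t\ge2\kappa$. Define
\[
W=D^\kappa\sum_{t=0}^{T-1}D^t,\qquad R=\frac WT,\qquad \overline W=\sum_{t=0}^{2T-1}D^t,\qquad H=NR^2\sum_{t\ge0}D^t,
\]
and $\mathcal E(\psi)=N^{-1}\ip\psi{(1-D)\psi}$. Comparing coefficients gives
\begin{equation}\label{eq:kernels}
W^2\le TD^\kappa\overline W,\qquad D^\kappa\overline W=(1+D^T)W .
\end{equation}
Apply Cauchy--Schwarz to the positive operator $1-zD$ and let $z\uparrow1$. This shows that $H$ is positive semidefinite, and that for finitely supported $u$ and $\psi$,
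\begin{equation}\label{eq:CS}
\ip u{R\psi}^2\le\ip u{Hu}\,\mathcal E(\psi).
\end{equation}

\subsection{A lower-tail inequality}

For a finitely supported measure $m$ on paths, let $|m|$ be its total mass, and define its \emph{overlap}
\[
S(m)=\max_{\pi:\,m(\pi)>0}\ \sum_{\pi':\,\pi'\text{ meets }\pi}m(\pi')\,p^{-|[\pi]\cap[\pi']|}.
\]
Here two paths meet if they share a vertex. We need the following weighted form of Janson's inequality \cite{Jan90}.

\begin{lemma}[Lower tail]\label{lem:janson}
Condition on a finite set $X$ of elements being open, and let
\[
Y=\sum_\pi m(\pi)\,p^{-|[\pi]\setminus X|}\,\one_{\{\pi\text{ open}\}}.
\]
Then $\p(Y\le|m|/2)\le\exp\big(-|m|/(8S(m))\big)$.
\end{lemma}

\begin{proof}
Write $S=S(m)$ and $g(t)=\E e^{-tY}$. Then $-g'(t)=\sum_\pi m(\pi)\E[e^{-tY}\mid\pi\text{ open}]$. Let $Y_\pi$ be the part of $Y$ coming from paths that meet $\pi$. We have $\E[Y_\pi\mid\pi\text{ open}]\le S$, and $Y-Y_\pi$ does not depend on $[\pi]$. The inequalities of Harris and Jensen therefore give $-g'(t)\ge|m|e^{-tS}g(t)$. Hence $g(1/S)\le\exp(-(1-e^{-1})|m|/S)$. Markov's inequality finishes the proof, as $\frac12-e^{-1}>\frac18$.
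\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We first single out paths that stay away from themselves. The absolute constant $C_0$ below is fixed in Lemma~\ref{lem:good}.

\begin{definition}[Thin and good paths]
For a walk $\pi=(x_0,\dots,x_n)$ with $n\le4T$, let $L_0(\pi)$ be the number of pairs $i<j$ with $x_i=x_j$, and let
\[
L(\pi)=\sum_{i\ne j}\sum_{k=1}^{4T}ND^k(x_i,x_j)\,\one_{\{|i-j|+k\ge3\}}.
\]
The walk is \emph{thin} if $L_0(\pi)=0$ and $L(\pi)\le1/\ell$. It is \emph{good} if it is thin and
\[
\ip{\one_\pi}{H\one_\pi}\le\eta^{1/2},\qquad N\|W\one_\pi\|^2\le C_0T .
\]
\end{definition}

Put $n_0=T/100$ and $\theta=\eta^{1/2}/n_0$.

\begin{definition}[States and marking]
A \emph{state} is a pair $(I_0,I_1)$ of disjoint finite sets of vertices. Write $M=I_0\cup I_1$ and $\sigma=\one_{I_1}-\one_{I_0}$.
\begin{enumerate}
\item The \emph{crowded} sets are $Z_b=\{x:NW^2\one_{I_b}(x)\ge1\}$ for $b\in\{0,1\}$, and $Z=Z_0\cup Z_1$.
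\item The \emph{guess} $f\colon V\to\{0,1\}$ equals $1$ on $Z_1$, equals $0$ on $Z_0\setminus Z_1$, and equals $\one_{\{H\sigma>\theta\}}$ outside $Z$.
\item The \emph{free} sets are $F_b=\{x\notin Z:f(x)=b\}$.
\item A good path with at least $n_0$ vertices in $F_{1-b}$ may be \emph{marked with label $b$}. This adds the first $n_0$ of those vertices to $I_b$.
\end{enumerate}
A state is \emph{reachable} if it arises from $(\varnothing,\varnothing)$ by one or more markings.
\end{definition}

Since $NW^2(x,x)\ge ND^{2\kappa}(x,x)=1$, we have $I_b\subseteq Z_b$. So each marking adds $n_0$ new vertices to $M$. Since $\sum_t\bar q_t<\infty$, the function $H\sigma$ vanishes at infinity, so $f$ has finite support.

\begin{lemma}[Properties of reachable states]\label{lem:inv}
With $C_1=4+100C_0$, every reachable state satisfies
\[
N\|W\one_M\|^2\le C_1|M|,\qquad \ip\sigma{H\sigma}\le3\eta^{1/2}|M|/n_0,\qquad |I_1|\ge|M|/4 .
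\]
\end{lemma}

\begin{proof}
Consider a marking that adds the set $A$. Since $A$ avoids $Z$ and lies on a good path, $N\|W\one_M\|^2$ increases by
\[
2\ip{NW^2\one_M}{\one_A}+N\|W\one_A\|^2\le4n_0+C_0T=C_1n_0 .
\]
If the label is $1$, then $H\sigma\le\theta$ on $A$, and $\ip\sigma{H\sigma}$ increases by at most $2\theta n_0+\eta^{1/2}=3\eta^{1/2}$. If the label is $0$, then $H\sigma>\theta$ on $A$, and it decreases by at least $2\theta n_0-\eta^{1/2}=\eta^{1/2}$. Therefore
\[
0\le\ip\sigma{H\sigma}\le\eta^{1/2}(3|I_1|-|I_0|)/n_0,
\]
which gives the last two claims.
\end{proof}

Put $\alpha_b=D^\kappa\one_{I_b}$, and say that $x$ is \emph{attached to $I_b$} if $\alpha_b(x)>0$. In the site model this means that $x$ has a neighbor in $I_b$. In the bond model it means that $x\in I_b$.

\begin{lemma}[Witness measures]\label{lem:key}
There are absolute constants $c_1,C_2>0$ with the following property. For every reachable state there is a finitely supported measure $m$ on paths such that
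\[
|m|\ge c_1|M|,\qquad S(m)\le C_2T/\ell,
\]
and one of the following descriptions applies to all paths in its support.
\begin{enumerate}
\item[(a)] For a fixed $b$, the path is good, starts at a vertex attached to $I_b$, and has at least $n_0$ vertices in $F_{1-b}$.
\item[(b)] The path joins a vertex attached to $I_1$ to a vertex attached to $I_0$.
\item[(c)] The path is good and has at least $n_0$ vertices in each of $F_0$ and $F_1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $\ell=\max(2,1600C_2/c_1)$ and then $\eta$ small. If $T_+$ exceeds an absolute constant, then $T=100\lfloor\eta T_+/100\rfloor$ satisfies the first two conditions in \eqref{eq:standing}, and $\ell/T\le C/T_+$. So it suffices to find an infinite cluster at $\Omega p=1+\ell/T$.

For each reachable state, fix a measure $m$ as in Lemma~\ref{lem:key}. By Lemma~\ref{lem:good} below, there is a good path $\pi_0$ of length $T$. Condition on $\pi_0$ being open, and let $\mathcal C$ be its cluster. Mark $\pi_0$ with label $1$. This is allowed, since $F_0=V$ in the empty state.

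Now run the following randomized procedure. Suppose that $\pi_0,\dots,\pi_j$ have been marked. Let $X_j$ be the set of their elements, and let $m_j$ be the measure belonging to the current state. Define $Y_j$ from $m_j$ and $X_j$ as in Lemma~\ref{lem:janson}. If $Y_j\le|m_j|/2$, stop. Otherwise choose $\pi_{j+1}$ among the open paths, giving $\pi$ the probability
\begin{equation}\label{eq:choice}
\frac{m_j(\pi)\,p^{-|[\pi]\setminus X_j|}}{Y_j}\le2\,\frac{m_j(\pi)}{|m_j|}\,p^{-|[\pi]\setminus X_j|}.
\end{equation}
Mark it with label $1$ if it lies in $\mathcal C$, and with label $0$ otherwise.

The procedure is well defined. By induction, all marked vertices lie on open paths, $I_1\subseteq\mathcal C$, and $I_0\cap\mathcal C=\varnothing$. In case (a), an open path in the support is connected to $I_b$. It therefore receives label $b$, and this marking is allowed. In case (b), no path in the support is open, so the procedure stops. In case (c), both labels are allowed.

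If $\mathcal C$ is finite, the procedure must stop, because $|M|\le4|I_1|\le4|\mathcal C|$.

Fix a sequence $\pi_1,\dots,\pi_j$ with allowed labels. It determines the sets $X_i$ and the measures $m_i$, and $|M|=(j+1)n_0$ in its final state. By the choice of $\ell$, we have $|m_j|/(8S(m_j))\ge2(j+1)$. All paths of the sequence are open with probability $\prod_{i=1}^jp^{|[\pi_i]\setminus X_{i-1}|}$, and this cancels the powers of $p$ in \eqref{eq:choice}. So by Lemma~\ref{lem:janson}, the procedure follows this sequence and then stops with probability at most
\[
2^j\prod_{i=1}^j\frac{m_{i-1}(\pi_i)}{|m_{i-1}|}\cdot\p\big(Y_j\le|m_j|/2\ \big|\ X_j\text{ open}\big)
\le2^je^{-2(j+1)}\prod_{i=1}^j\frac{m_{i-1}(\pi_i)}{|m_{i-1}|}.
\]
Sum over the paths and over the at most two labels in each step. This gives
\[
\p(|\mathcal C|<\infty\mid\pi_0\text{ open})\le\sum_{j\ge0}4^je^{-2(j+1)}<1 .\qedhere
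\]
\end{proof}

\section{Bounds on random paths}\label{sec:paths}

Call an edge $\{y,y'\}$ \emph{light} if $ND^2(y,y')\le\eta^{1/3}$, and \emph{heavy} otherwise. In the bond model all edges are light.

\begin{lemma}[Random paths are good]\label{lem:good}
Let $\pi$ be a random walk of a fixed length at most $3T$, of one of two kinds:
\begin{enumerate}
\item[(i)] simple random walk from a given vertex;
\item[(ii)] a given light edge $\{y,y'\}$, with independent simple random walks of given lengths attached at $y$ and $y'$.
\end{enumerate}
Then $\E[L_0(\pi)+L(\pi)]\le C\eta^{1/3}$. If $C_0$ is a large absolute constant, then $\pi$ is good with probability at least $999/1000$.
\end{lemma}

\begin{proof}
Consider indices $i\le j$, and put $s=j-i$. If the given edge does not lie between them, then $\E D^k(x_i,x_j)\le q_{s+k}$. There are at most $4T$ such pairs for each $s$. If it does lie between them, then $\E D^k(x_i,x_j)=D^{s+k-1}(y,y')$. There are at most $s$ such pairs. Using \eqref{eq:small}, we get
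\begin{align*}
\E L_0&\le4T\sum_{t\ge2}q_t+\sum_{s=2}^{3T}s\,\bar q_{s-1}\le C\eta,\\
\E L&\le CT\sum_{t\ge3}\min(t,T)Nq_t+C\sum_{t\ge2}\min(t,T)^2ND^t(y,y')\le C\eta^{1/3}.
\end{align*}
The last sum is present only for walks of kind (ii), and its term $t=2$ is bounded by lightness.

The coefficient of $D^k$ in $W^2$ is at most $\min(k+1,T)$. Its coefficient in $H$ is at most $N\min(k+1,T)^2/T^2$. Both vanish for $k<2\kappa$. The same count of pairs therefore gives
\begin{align*}
\E\ip{\one_\pi}{H\one_\pi}&\le\frac CT\sum_{t\ge2\kappa}\min(t+1,T)^3N\bar q_t\le\frac CT+C\eta\le C\eta,\\
\E\,N\|W\one_\pi\|^2&\le CT\sum_{t\ge2\kappa}\min(t+1,T)^2N\bar q_t\le CT .
\end{align*}
Here we used $N\bar q_t\le1$ for the terms with $t\le3$. Markov's inequality completes the proof.
\end{proof}

The next lemma is the only place where $\lambda>1$ is used. Its factor $T/\ell$ is the length over which two paths can profitably run together.

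\begin{lemma}[Overlap with a thin path]\label{lem:overlap}
Let $\pi$ be thin, and let $\alpha,\alpha'\colon V\to[0,\infty)$.
\begin{enumerate}
\item[(i)] For $n\le4T$, summing over paths $\pi'$ of length $n$ that meet $\pi$,
\[
\sum_{\pi'}\alpha(x_0')\,\Omega^{-n}p^{-|[\pi]\cap[\pi']|}\le\frac{6T}\ell\sum_{x\in\pi}\sum_{k=0}^nND^k\alpha(x).
\]
\item[(ii)] Sum over paths $\pi'$ with a distinguished vertex $z$ that divides $\pi'$ into two parts of length less than $2T$, both meeting $\pi$. Here $z$ belongs to both parts. Then
\[
\sum_{\pi',z}N\alpha(x_0')\,\alpha'(x'_{|\pi'|})\,\Omega^{-|\pi'|}p^{-|[\pi]\cap[\pi']|}
\le\frac{5T}\ell\Big(\sum_{x\in\pi}N\overline W\alpha(x)\Big)\Big(\sum_{x\in\pi}N\overline W\alpha'(x)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Distribute the factor $p^{-|[\pi]\cap[\pi']|}$ over the steps of $\pi'$. A step along an edge of $\pi$ gets the factor $1/p$, so its total weight is $1/(\Omega p)=1/\lambda$. Any other step that lands on $\pi$ gets a factor of at most $N$. So does the starting vertex, if it lies on $\pi$.

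Split $\pi'$ into an \emph{entry}, up to its first visit to $\pi$; a \emph{middle}; and an \emph{exit}, after its last visit. The middle alternates between \emph{runs} along $\pi$, possibly of length zero, and \emph{jumps}. A jump joins two distinct vertices of $\pi$ without using an edge or another vertex of $\pi$.

Since $\pi'$ is self-avoiding, a run is determined by its endpoints. The run from $x_i$ to $x_j$ has weight $\lambda^{-|i-j|}$, so all runs from a given vertex have total weight at most $1+2T/\ell\le3T/\ell$. A jump of length $k$ from $x_i$ to $x_j$ satisfies $|i-j|+k\ge3$, and these jumps have total weight at most $ND^k(x_i,x_j)$. Hence, from any given vertex, a run followed by a jump has total weight at most $L(\pi)\le1/\ell$.

For (i), the entries ending at $x$ have weight at most $\sum_{k\le n}ND^k\alpha(x)$. The middles from $x$ have weight at most $\sum_{r\ge0}\ell^{-r}\cdot3T/\ell\le6T/\ell$. The exits, whose length is then determined, have weight at most $1$.

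For (ii), the vertex $z$ lies in the middle. The entries ending at $x_i$ have weight at most $N\overline W\alpha(x_i)$. The exits from $x_j$, together with the prefactor $N$, have weight at most $N\overline W\alpha'(x_j)$. The middle from $x_i$ to $x_j$ without jumps, together with the choice of $z$, contributes $(|i-j|+1)\lambda^{-|i-j|}\le T/\ell$. Middles with jumps have weight at most $\sum_{r\ge1}\ell^{-r}\le2/\ell$, and there are at most $2T$ choices of $z$.
\end{proof}

\section{Construction of the witness measures}\label{sec:witness}

We prove Lemma~\ref{lem:key}. Fix a reachable state. We distinguish three cases, which correspond to the three descriptions in the lemma.
\begin{center}
\begin{tabular}{c|l|l}
case & condition & meaning\\ \hline
(a) & $\ip{\one_{I_b}}{R^2\one_{F_{1-b}}}\ge|M|/48$ for some $b$ & marks lie near free vertices of the other class\\
(b) & $\ip{\one_{I_b}}{R^2\one_{Z_{1-b}}}\ge|M|/48$ for some $b$ & marks of opposite labels lie near each other\\
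(c) & neither (a) nor (b) & the guess agrees with the marks
\end{tabular}
\end{center}
Put $U_b=N\overline W\alpha_b$. By \eqref{eq:kernels} and Lemma~\ref{lem:inv},
\begin{equation}\label{eq:U}
N^{-1}\|U_b\|^2\le4C_1|M|,\qquad NW^2\one_{I_b}\le TU_b .
\end{equation}

\subsection{Analysis of case (a)}

Let $m_0(\pi)=\alpha_b(x_0)\Omega^{-|\pi|}$ on walks of length $2T-1$. Its mass is $|I_b|\le|M|$. Let $\nu(\pi)\le2T$ count the indices $i$ with $x_i\in F_{1-b}$. By \eqref{eq:kernels},
\[
\int\nu\,dm_0=\ip{\one_{I_b}}{D^\kappa\overline W\one_{F_{1-b}}}\ge T|M|/48 .
\]
So the walks with $\nu\ge T/96$ have mass at least $|M|/192$.

By Lemma~\ref{lem:good}, the walks that are not good have mass at most $|M|/1000$. Let $E(\pi)=\sum_iU_b(x_i)$. Then $\int E\,dm_0=N^{-1}\|U_b\|^2\le4C_1|M|$. So the walks with $E>4000C_1$ also have mass at most $|M|/1000$.

Let $m$ be the restriction of $m_0$ to good paths with $\nu\ge T/96$ and $E\le4000C_1$. Then $|m|\ge|M|/400$. Lemma~\ref{lem:overlap}(i) gives $S(m)\le24000\,C_1T/\ell$.

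\subsection{Analysis of case (b)}

Consider pairs $(\pi^1,\pi^0)$ of walks of length less than $2T$, which start at vertices $y^1,y^0$ and end at a common vertex $z$. Give such a pair the weight
\[
m_0(\pi^1,\pi^0)=\frac{N\,\alpha_1(y^1)\,\Omega^{-|\pi^1|}\,\alpha_0(y^0)\,\Omega^{-|\pi^0|}}{\max\{1,\,TU_0(z),\,TU_1(z)\}}.
\]
Let $\pi$ be $\pi^1$ followed by the reversal of $\pi^0$. Summing out one of the two walks shows that, for $a\in\{0,1\}$,
\begin{equation}\label{eq:marginal}
\text{the marginal weight of $\pi^a$ is at most }\ T^{-1}\alpha_a(y^a)\,\Omega^{-|\pi^a|}.
\end{equation}

\underline{The total mass.} We have
\[
|m_0|=\frac1N\sum_z\frac{U_0(z)U_1(z)}{\max\{1,\,TU_0(z),\,TU_1(z)\}}.
\]
By \eqref{eq:U} and the condition of this case, $(NT)^{-1}\sum_{z\in Z_{1-b}}U_b(z)\ge|M|/48$. Put $\Lambda=384C_1$. The vertices with $TU_b>\Lambda$ contribute at most $(N\Lambda)^{-1}\|U_b\|^2\le|M|/96$ to this sum.

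At the remaining vertices of $Z_{1-b}$ we have $TU_{1-b}\ge1$ and $TU_b\le\Lambda$. There the summand in $|m_0|$ is at least $U_b/(T\Lambda)$. Thus
\[
|m_0|\ge|M|/(96\Lambda).
\]

\underline{Thinness.} We bound $\int(L_0+L)(\pi)\,dm_0$. Pairs of indices within one of the two walks contribute at most $C\eta^{1/3}|M|$, by \eqref{eq:marginal} and Lemma~\ref{lem:good}.

For pairs strictly on opposite sides of $z$, bound the denominator of $m_0$ from below by $1$. If the indices differ by $s$, there are at most $s$ positions for $z$ between them. So these pairs contribute at most $2N^{-1}\ip{U_1}{\Theta U_0}$, where
\[
\Theta(x,y)=\sum_{s=2}^{4T}s\,D^s(x,y)\Big(\one_{\{x=y\}}+\sum_{k=1}^{4T}ND^k(x,y)\Big).
\]
This matrix is symmetric. By \eqref{eq:small}, its row sums are at most
\[
\sum_{s=2}^{4T}s\,q_s+\sum_{t=3}^{8T}t^2Nq_t\le C\eta .
\]
Its operator norm is therefore at most $C\eta$, and \eqref{eq:U} bounds the contribution by $C\eta|M|$. Altogether, the pairs for which $\pi$ is not thin have mass at most $C\ell\eta^{1/3}|M|$.

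\underline{The overlap.} Let $E(\pi)=\sum_i(U_0+U_1)(x_i)$. By \eqref{eq:marginal} and \eqref{eq:U},
\[
\int E\,dm_0\le\frac2N\,\|U_0+U_1\|^2\le32C_1|M| .
\]
Restrict $m_0$ to the pairs for which $\pi$ is thin and $E(\pi)\le C_3$, and let $m$ be the resulting measure on paths. For a large absolute constant $C_3$ and small $\eta$, we have $|m|\ge|M|/(200\Lambda)$.

Fix $\pi$ in the support of $m$, and consider the pairs that give a path meeting $\pi$. Suppose first that only one specified walk of the pair meets $\pi$. By \eqref{eq:marginal} and Lemma~\ref{lem:overlap}(i), applied to each of the $2T$ possible lengths, these pairs contribute at most $12C_3T/\ell$ to the overlap. The pairs in which both walks meet $\pi$ contribute at most $5C_3^2T/\ell$, by Lemma~\ref{lem:overlap}(ii). Hence $S(m)\le CT/\ell$.

\subsection{Analysis of case (c)}

Smooth the guess by setting
\[
\phi=Rf,\qquad \psi=\min\{1,\max\{0,3\phi-1\}\}.
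\]
Both functions have finite support.

\underline{The energy of $\psi$ is large.} We have $\psi\le\frac32\phi$ and $1-\psi\le\frac32(1-\phi)$. Also $\{f=1-b\}\subseteq F_{1-b}\cup Z_{1-b}$. Since (a) and (b) fail,
\[
\ip{\one_{I_1}}{R^2(1-f)}\le\frac{|M|}{24},\qquad \ip{\one_{I_0}}{R^2f}\le\frac{|M|}{24}.
\]
Therefore $\ip\sigma{R\psi}\ge|I_1|-|M|/8\ge|M|/8$. By \eqref{eq:CS} and Lemma~\ref{lem:inv},
\begin{equation}\label{eq:energy}
\mathcal E(\psi)\ge c\,\eta^{-1/2}\,T|M| .
\end{equation}

\underline{Heavy edges carry little energy.} Only the site model needs an argument. We have $\sum_{y'\sim y}\Omega D^2(y,y')=\Omega^2D^3(y,y)\le\eta\Omega$. So each vertex lies on at most $\eta^{2/3}\Omega$ heavy edges. The endpoints $y,y'$ of a heavy edge have more than $\eta^{1/3}\Omega$ common neighbors $z$. Average the inequality
\[
(\psi(y)-\psi(y'))^2\le2(\psi(y)-\psi(z))^2+2(\psi(y')-\psi(z))^2
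\]
over these $z$, and sum over the heavy edges. This shows that heavy edges carry at most a fraction $4\eta^{1/3}\le\frac12$ of $\mathcal E(\psi)$.

\underline{Many good paths see both classes.} Give every walk of length $3T$ the weight
\[
m_0(\pi)=\frac{\Omega^{-3T}}{NT^2}.
\]
Let $g(y,y')=(\psi(y)-\psi(y'))_+^2$ on light edges, and $g=0$ on heavy ones. Put $Q(\pi)=\sum_{i=T}^{2T-1}g(x_i,x_{i+1})$. By stationarity,
\begin{equation}\label{eq:Q}
\int Q\,dm_0=\frac1{NT}\sum_{y,y'}D(y,y')g(y,y')\ge\frac{\mathcal E(\psi)}{2T}.
\end{equation}
The probability measure proportional to $Q\,dm_0$ is a mixture of laws of kind (ii) in Lemma~\ref{lem:good}. In each of them, both attached walks have length at least $T$, and $\psi(y)>\psi(y')$. In particular, $\phi(y)>1/3$ and $\phi(y')<2/3$. Fix one of these laws.

The number $\phi(y)$ is the expected fraction of the times $\kappa,\dots,\kappa+T-1$ at which the walk from $y$ is in $\{f=1\}$. So that walk spends at least $T/6$ times in $\{f=1\}$ with probability at least $1/5$. Likewise, and independently, the walk from $y'$ spends at least $T/6$ times in $\{f=0\}$ with probability at least $1/5$.

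Next we bound $Q$. We have $|\phi-D\phi|=T^{-1}|D^\kappa(f-D^Tf)|\le1/T$. So for a simple random walk $(X_t)$ from any vertex,
\[
\E\sum_{t<T}(\phi(X_{t+1})-\phi(X_t))^2
=\E\big[\phi(X_T)^2-\phi(X_0)^2\big]+2\,\E\sum_{t<T}\phi(X_t)(\phi-D\phi)(X_t)\le3 .
\]
Since $\psi$ is a $3$-Lipschitz function of $\phi$, it follows that $\E Q\le1+2\cdot27=55$.

Consider the event that $\pi$ is good, has at least $T/6$ vertices in each of $\{f=0\}$ and $\{f=1\}$, and satisfies $Q\le5500$. Its probability is at least $\frac1{25}-\frac1{1000}-\frac1{100}>\frac1{50}$. By \eqref{eq:Q} and \eqref{eq:energy}, this set of paths has $m_0$-mass at least $c\,\eta^{-1/2}|M|$.

\underline{Few paths are crowded.} We have $|Z|\le\sum_xNW^2\one_M(x)=NT^2|M|$. Hence
\[
\int\#\{i:x_i\in Z\}\,dm_0=\frac{(3T+1)|Z|}{NT^2}\le4T|M| .
\]
So the walks with at least $T/10$ vertices in $Z$ have mass at most $40|M|$.

Remove these walks from the set found in the previous step, and let $m$ be the restriction of $m_0$ to what remains. It has finite support, because $f$ does. Each of its paths has at least $T/6-T/10\ge n_0$ vertices in each of $F_0$ and $F_1$. For small $\eta$, we have $|m|\ge|M|$. Finally, Lemma~\ref{lem:overlap}(i) with $\alpha\equiv1/(NT^2)$ gives
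\[
S(m)\le\frac{6T}\ell\cdot\frac{(3T+1)^2}{T^2}\le\frac{96T}\ell .
\]
This completes the proof of Lemma~\ref{lem:key}, and with it the proof of Theorem~\ref{thm:upper}.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

In this section $G$ is vertex-transitive, $o$ is a fixed vertex and $\lambda=\Omega p$. We no longer assume \eqref{eq:standing}. Short and long cycles are treated separately.

\begin{lemma}[Short cycles]\label{lem:short}
We have $\Omega p_c-1\ge c\,(\Omega^{-1}+Nq_3+Nq_4)$.
\end{lemma}

\begin{proof}
Recall that $q_3,q_4\le1/\Omega$. For bond percolation, and for $\Omega\le3$, the bound $p_c\ge1/(\Omega-1)$ therefore suffices. Consider site percolation with $\Omega\ge4$ and $1\le\lambda\le2$.

Let $n_y$ be the number of common neighbors of $o$ and $y$, and put
\[
\varphi=p\sum_{y:\,{\rm dist}(o,y)=2}\big(1-(1-p)^{n_y}\big).
\]
Along a shortest open path, vertices two steps apart are at graph distance $2$. By the BK inequality, such a path of length $2k$ from $o$ exists with probability at most $\varphi^k$. So $\varphi<1$ implies $p\le p_c$.

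Since $pn_y\le2$ and $p\le1/2$,
\[
1-(1-p)^{n_y}\le pn_y-\p({\rm Bin}(n_y,p)=2)\le pn_y-cp^2n_y(n_y-1).
\]
For the vertices within distance $1$ of $o$, which are missing from $\varphi$, we use $pn_y\ge\frac12pn_y+\frac14p^2n_y(n_y-1)$. Moreover,
\[
\sum_yn_y=\Omega^2,\qquad \sum_{{\rm dist}(o,y)\le1}n_y=\Omega+\Omega^3q_3,\qquad \sum_yn_y^2=\Omega^4q_4 .
\]
Taking $c\le1/8$, we obtain
\[
\varphi\le\lambda^2\Big(1-\tfrac12(\Omega^{-1}+\Omega q_3)-c\lambda(\Omega q_4-\Omega^{-1})\Big)\le\lambda^2\Big(1-c\,(\Omega^{-1}+\Omega q_3+\Omega q_4)\Big).
\]
This proves the lemma.
\end{proof}

\begin{lemma}[Long cycles]\label{lem:long}
For every integer $T\ge24$,
\[
\Omega p_c-1\ge c\Big(N\sum_{t=24}^Tt\,q_t-CT\,B_-(T)^2\Big).
\]
\end{lemma}

\begin{proof}
Take $\lambda=1-1/T$. Let $Y_x$ count the open paths from $o$ to $x$ of length at least $\kappa$. In the site model we do not require the two endpoints to be open. Put
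\[
\chi=N^{-1}\sum_x\p(Y_x\ge1).
\]
We first recall the mean-field bound $\Omega p_c\ge\lambda+1/\chi$ (cf.\ \cite{AN84}). Raise $p$ to $p+r$ in the standard coupling, and split an open path at the newly opened elements. The BK inequality gives $\chi(p+r)\le\sum_{k\ge0}(\Omega r)^k\chi^{k+1}$, which is finite if $\Omega r<1/\chi$.

Next, $N^{-1}\sum_x\E Y_x\le\sum_{n\ge0}\lambda^n=T$ and $\one_{\{Y_x\ge1\}}\le Y_x-\one_{\{Y_x\ge2\}}$. So $\chi\le T-\Xi$, where $\Xi=N^{-1}\sum_x\p(Y_x\ge2)$. Consequently,
\begin{equation}\label{eq:Xi}
\Omega p_c-1\ge\frac1{T-\Xi}-\frac1T\ge\frac\Xi{T^2}.
\end{equation}

We bound $\Xi$ from below by configurations with exactly one loop. A \emph{shape} is an abstract graph made of three parts: a tail from a root to a vertex $u$; two arcs of positive length from $u$ to a vertex $v$; and a tail from $v$ to an endpoint. We require both tails to have length in $[1,T]$, and the cycle to have length $t\in[24,T]$. There are $T^2(t-1)$ shapes with a given $t$, and each has $n\le3T$ edges.

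Map a shape to $G$ by a homomorphism that sends the root to $o$, and give each homomorphism the weight $\Omega^{-n}$. The total weight is $q_t$. If the map is injective and sends the endpoint to $x$, then its image is open with probability $p^{n-2\kappa}$, and
\[
N^{-1}p^{n-2\kappa}=N\lambda^{n-2\kappa}\Omega^{-n}\ge cN\Omega^{-n}.
\]
An \emph{ear} is a path between two vertices of the image that uses no edge and no further vertex of the image. If the image is open and no ear is open, then $Y_x=2$. The configuration then determines the shape and the map, up to exchanging the arcs.

For vertices $y\ne z$ of the shape, at distance $s$ in the shape, write $\bar y,\bar z$ for their images. Set
\[
\beta=\sum_{\{y,z\}}\Big(\one_{\{\bar y=\bar z\}}+2N\sum_{k\ge1:\,s+k\ge3}\lambda^kD^k(\bar y,\bar z)\Big).
\]
Then $\beta\ge1$ for maps that are not injective. For injective maps, $\beta$ bounds the conditional probability that some ear is open. Hence
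\begin{equation}\label{eq:beta}
\Xi\ge cN\sum_{\text{shapes}}\ \sum_{\text{maps}}\Omega^{-n}(1-\beta).
\end{equation}

Fix $y,z$ and a geodesic between them in the shape. It covers at most half of the cycle. So the cycle contains an arc of length at least $t/6$ that shares no edge with the geodesic and has none of $u,v,y,z$ in its interior. Summing over the interior of this arc gives at most $\bar q_{\lceil t/6\rceil}$. The rest of the shape is a tree containing the geodesic. Therefore, for every $k\ge0$,
\[
\sum_{\text{maps}}\Omega^{-n}D^k(\bar y,\bar z)\le\bar q_{\lceil t/6\rceil}\,q_{s+k}.
\]
There are at most $CT$ pairs at each distance $s\le3T$. It follows that
\[
\sum_{\text{maps}}\Omega^{-n}\beta
\le CT\,\bar q_{\lceil t/6\rceil}\Big(\frac1\Omega+N\sum_{r\ge3}re^{-r/T}q_r\Big)
\le CT\,\bar q_{\lceil t/6\rceil}\,B_-(T),
\]
where we used \eqref{eq:doubling} for the terms with $r>T$.

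Finally, $\lceil t/6\rceil\ge4$, so Observation~\ref{obs} gives $\sum_{t=24}^TtN\bar q_{\lceil t/6\rceil}\le CB_-(T)$. Inserting these bounds into \eqref{eq:beta} and \eqref{eq:Xi} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $T=\lfloor c_0T_-\rfloor$, where $c_0$ is a small absolute constant. By maximality of $T_-$, we have $B_-(T_-+1)>1/(T_-+1)$. Recall that $q_t\le q_4$ for $t\ge4$.

If $T<24$, then $T_-$ is bounded, and $B_-(T_-+1)\le C(\Omega^{-1}+Nq_3+Nq_4)$. Lemma~\ref{lem:short} then gives the claim.

If $T\ge24$, then $TB_-(T)\le c_0$, and \eqref{eq:doubling} gives $B_-(T)\ge c\,c_0^2/T_-$. Suppose that the terms with $t\ge24$ make up at least half of $B_-(T)$. Then Lemma~\ref{lem:long} gives $\Omega p_c-1\ge c\,(\frac12-Cc_0)B_-(T)$, which suffices for small $c_0$. Otherwise $B_-(T)\le C(\Omega^{-1}+Nq_3+Nq_4)$, and Lemma~\ref{lem:short} applies again.
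\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Use \eqref{eq:decay} with $s=\lfloor T_-/2\rfloor$, together with Observation~\ref{obs}. For a constant $K'=K'(K,\delta)$, this gives
\[
N\sum_{t>T_-}q_t\le K'B_-(T_-)/T_-\le K'/T_-^2 .
\]
Hence $B_+(T_-)\le(1+K')/T_-$, and so $T_+\ge\lfloor T_-/(1+K')\rfloor$. Now apply Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

\end{document}
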